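\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\bfs}{\mathbf{s}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfX}{\mathbf{X}}
\newcommand{\bfY}{\mathbf{Y}}
\newcommand{\bfone}{\boldsymbol{1}}
\newcommand{\bfzero}{\boldsymbol{0}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ip}[2]{\langle #1, #2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tQ}{\widetilde{Q}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\grad}{grad}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
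\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremnonumber}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title[Dimension-Free Limit Theorems for Stable Polynomials]{Dimension-Free Local Limit Theorem and Berry--Esseen Inequality for Stable Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random variable whose generating function has only real zeros is nearly normal as soon as its variance is large. We prove the multivariate form of this principle with constants that do not depend on the dimension. For every stable polynomial with non-negative coefficients, the saddle point approximation of a coefficient is correct up to a factor $\exp(O(\tr\Sigma^{-1}))$, where $\Sigma$ is the variance-covariance matrix at the saddle point. The corresponding distribution is within $O(\sqrt{\tr\Sigma^{-1}})$ of a rounded normal distribution in total variation. Both orders are optimal. As an application, we prove the conjecture of Isaev, McKay and Zhang that Pauling's estimate for the residual entropy is asymptotically correct for all regular graphs of growing degree.
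\end{abstract}

\maketitle

\section{Introduction}
Normal limit laws in combinatorics are usually read off from a generating function, and two criteria are in common use. The first is Hwang's quasi-power theorem~\cite{Hwang}. Heuberger and Kropf~\cite{HK} extended it, with the optimal speed of convergence, to random vectors of any fixed dimension $m$. Their constants depend on $m$ and on the quasi-power expansion. Moreover, such an expansion does not determine single coefficients, as the example $(1+z^2)^n$ shows. Local limit theorems need further hypotheses, see Bender and Richmond~\cite{BR}.

The second criterion concerns the zeros of the generating function. It requires no asymptotic expansion, has absolute constants, and includes a local statement.

\begin{theoremnonumber}[Harper~\cite{Harper}, Bender~\cite{Bender}; see \cite{Pitman} for the error terms]
Let $X$ have mean $\mu$ and variance $\sigma^2>0$, and suppose that $\E(z^X)$ is a polynomial with only real zeros. Then, uniformly in $x\in\R$ and $k\in\Z$,
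\begin{equation*}
\P(X\le x)=\Phi\Bigl(\frac{x-\mu}{\sigma}\Bigr)+O\Bigl(\frac1\sigma\Bigr),\qquad
\sigma\,\P(X=k)=\Phi'\Bigl(\frac{k-\mu}{\sigma}\Bigr)+O\Bigl(\frac1\sigma\Bigr),
\end{equation*}
where $\Phi$ is the standard normal distribution function.
\end{theoremnonumber}

The multivariate counterpart of having only real zeros is stability. A Laurent polynomial in $z_1,\ldots,z_m$ is \emph{stable} if it has no zero with $\Im z_j>0$ for all $j$. We call a random vector $\bfX$ with finitely many values in $\Z^m$ \emph{real stable} if $\E(\bfz^{\bfX})$ is stable. Examples are the occupation numbers of determinantal processes, random spanning trees and all other strongly Rayleigh measures~\cite{BBL}, as well as the degree sequences of random orientations. In dimension one, a real stable variable is a sum of independent Bernoulli variables. In higher dimension, the generating function need not factor.

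Ghosh, Liggett and Pemantle~\cite{GLP} proved a central limit theorem for real stable vectors under a growth condition on the variance, which Michelen and Sahasrabudhe~\cite{MS} removed. These theorems give convergence in distribution in fixed dimension, after scaling by the largest variance. For unbounded dimension, Gurvits's capacity method~\cite{Gurvits, BLP} bounds coefficients from both sides, but in general leaves a gap that is at least exponential in $m$. Gaussian formulas in growing dimension were obtained for sums of independent vectors under regularity assumptions, notably by Barvinok and Hartigan~\cite{BH10, BH13}. The recent Berry--Esseen inequalities of Ling~\cite{Ling} and Zhilova~\cite{Zhilova} also concern independent summands, and convex sets rather than single points.

In this article, we prove both parts of the theorem above for all real stable vectors, with absolute constants. The local results are stated in this section and the Berry--Esseen inequality in Section~\ref{sec:BE}. Applications follow in Section~\ref{sec:examples}. Section~\ref{sec:forms} introduces the quadratic forms on which all proofs rest. The upper bound for point probabilities and the Berry--Esseen inequality are proved in Section~\ref{sec:upper}. Section~\ref{sec:tilt} contains an inequality for variance-covariance matrices, which leads to the lower bound in Section~\ref{sec:lower}.

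Throughout, \emph{all $O$-constants are absolute}, and so is the constant $C$, which may change from line to line. Vectors are printed in boldface, $\bfe_j$ is a unit vector, $\bfone_A$ is the indicator vector of a set $A$, and $\norm{\cdot}$ is the maximum norm. For real symmetric matrices, $M\preceq M'$ means that $M'-M$ is positive semi-definite, $M[\bfv]$ stands for $\bar\bfv^\top M\bfv$, and $M_W$ is the principal submatrix with index set $W$. The \emph{tilt} of $\bfX$ by $\bft\in\R^m$ is the distribution proportional to $e^{\ip{\bft}{\bfx}}\P(\bfX=\bfx)$.

The first main result is a saddle point formula for all stable polynomials.

\begin{theorem}\label{th:local}
Let $G$ be a stable polynomial in $m$ variables with non-negative coefficients, and let $\bfk\in\Z^m$ lie in the interior of its Newton polytope. Let $\bft^*$ minimise
\begin{equation*}
f(\bft)=\log G(e^{t_1},\ldots,e^{t_m})-\ip{\bfk}{\bft},
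\end{equation*}
and let $\Sigma$ be the Hessian of $f$ at $\bft^*$. Then
\begin{equation}\label{eq:local}
[\bfz^{\bfk}]\,G(\bfz)=\frac{e^{f(\bft^*)}}{\sqrt{\det(2\pi\Sigma)}}\exp\bigl(O(\tr\Sigma^{-1})\bigr).
\end{equation}
\end{theorem}

For a homogeneous polynomial, one first sets one variable equal to $1$. If all eigenvalues of $\Sigma$ are at least $\phi$, then \eqref{eq:local} is an asymptotic formula for $m=o(\phi)$, and it gives the order of magnitude for $m=O(\phi)$.

The error term cannot be improved. For $G=\prod_j(1+z_j)^n$ and the central coefficient, Stirling's formula shows that the last factor is $\exp(-(\frac1{16}+o(1))\tr\Sigma^{-1})$ as $n\to\infty$, for every $m$. Nor can stability be replaced by ultra log-concavity: a symmetric binomial distribution restricted to its $n^{1/3}$ central values is nearly uniform.

Theorem~\ref{th:local} follows from two inequalities, each of which holds more generally.

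\begin{theorem}\label{th:bounds}
Let $\bfX$ be real stable with variance-covariance matrix $\Sigma$, and let $\bfk\in\Z^m$. If $\Sigma$ is non-singular, then
\begin{equation}\label{eq:upper}
\P(\bfX=\bfk)\le\frac{\exp(C\tr\Sigma^{-1})}{\sqrt{\det(2\pi\Sigma)}}.
\end{equation}
If $\E(\bfX)=\bfk$, then, for singular as well as non-singular $\Sigma$,
\begin{equation}\label{eq:lower}
\P(\bfX=\bfk)\ge\frac1{\sqrt{\det(CI+2\pi\Sigma)}}.
\end{equation}
\end{theorem}

The next corollary remains informative when $\Sigma$ has many small or vanishing eigenvalues.

\begin{corollary}\label{cor:singular}
Let $\bfX$ be real stable with $\E(\bfX)=\bfk\in\Z^m$, and set $T=\tr(I+2\pi\Sigma)^{-1}$. Then
\begin{equation}\label{eq:singular}
\P(\bfX=\bfk)=\frac1{\sqrt{\det(I+2\pi\Sigma)}}\exp\Bigl(O\Bigl(T\log\frac{em}{T}\Bigr)\Bigr).
\end{equation}
If moreover $\abs{\Sigma_{jl}}\le1$ for all $j\ne l$, then, with $\eta=\sum_j(1+\Sigma_{jj})^{-1}$,
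\begin{equation}\label{eq:independent}
\P(\bfX=\bfk)=\prod_{j=1}^m\frac1{\sqrt{1+2\pi\Sigma_{jj}}}\cdot\exp\Bigl(O\Bigl(\eta\log\frac{em}{\eta}\Bigr)\Bigr).
\end{equation}
\end{corollary}

The logarithm in \eqref{eq:singular} is necessary. For $n\to\infty$ balls thrown uniformly into $m$ boxes, $T$ tends to $1$ and the last factor tends to $\sqrt m$.

Like Gurvits~\cite{Gurvits}, we eliminate one variable at a time. The new task is to follow the determinant through this process. We show that conditioning on one coordinate replaces $\Sigma$ by its Schur complement up to a controlled error, and that there is always a coordinate for which this error is small enough. No multivariate Fourier integral is used.

\section{A Berry--Esseen Inequality}\label{sec:BE}
Let $H(\bfX)=-\sum_{\bfx}\P(\bfX=\bfx)\log\P(\bfX=\bfx)$ be the entropy of $\bfX$. We write $\lfloor\bfY\rceil$ for the vector obtained by rounding every coordinate of $\bfY$ to the nearest integer. The second main result compares $\bfX$ with a normal distribution on all sets at once.

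\begin{theorem}\label{th:BE}
Let $\bfX$ be real stable with non-singular variance-covariance matrix $\Sigma$. Let $\bfY$ be normally distributed with the same mean and the same variance-covariance matrix. Then
\begin{align}
H(\bfX)-\tfrac12\log\det(2\pi e\Sigma)&=O(\tr\Sigma^{-1}),\label{eq:entropy}\\
\sup_{A\subseteq\Z^m}\abs[\big]{\P(\bfX\in A)-\P(\lfloor\bfY\rceil\in A)}&=O\bigl(\sqrt{\tr\Sigma^{-1}}\bigr),\label{eq:TV}\\
\sup_{\bfx\in\R^m}\abs[\big]{\P(\bfX\le\bfx)-\P(\bfY\le\bfx)}&=O\bigl(\sqrt{\tr\Sigma^{-1}}\bigr).\label{eq:Kolmogorov}
\end{align}
\end{theorem}

In the non-degenerate case of the quasi-power theorem of \cite{HK}, the eigenvalues of $\Sigma$ have the order of the exponent $\phi_n$. For real stable vectors, the speed $\phi_n^{-1/2}$ of that theorem thus holds in total variation, and the dimension enters only through a factor $\sqrt m$. In Theorem~\ref{th:BE}, the eigenvalues may also have entirely different orders of magnitude.

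For the binomial distribution with parameters $n$ and $1/3$, the distances in \eqref{eq:TV} and \eqref{eq:Kolmogorov} have exact order $n^{-1/2}$. The Hellinger affinity is multiplicative, so for $m$ independent copies the distance in \eqref{eq:TV} tends to zero only if $m=o(n)$, that is, only if $\tr\Sigma^{-1}\to0$.

\section{Examples of High-Dimensional Limit Theorems}\label{sec:examples}

\subsection{Eulerian Orientations}
Consider a simple graph with $m$ vertices, edge set $E$ and positive even degrees $d_1,\ldots,d_m$. An orientation is Eulerian if every vertex $j$ has out-degree $d_j/2$. Let $\mathrm{EO}$ be the number of such orientations. The quantity $\frac1m\log\mathrm{EO}$ is the residual entropy of the ice model on the graph. Treating the vertices as independent gives Pauling's estimate
\begin{equation*}
\widehat{\mathrm{EO}}=2^{-\abs{E}}\prod_{j=1}^m\binom{d_j}{d_j/2}.
\end{equation*}
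Schrijver~\cite{Schrijver} proved that it is a lower bound, and gave an upper bound which is larger by a factor of order $d_j^{1/4}$ for every vertex. Isaev, McKay and Zhang~\cite{IMZ} conjectured that the estimate gives the residual entropy up to $o(1)$ for all regular graphs of growing degree. In \cite{HIMZ}, this was shown under restrictions on the number of short circuits. We obtain it for all graphs, regular or not, with the optimal error.

\begin{corollary}
If $d$ is the harmonic mean of the degrees, then
\begin{equation*}
\frac1m\log\mathrm{EO}=\frac1m\log\widehat{\mathrm{EO}}+O\Bigl(\frac{\log d}{d}\Bigr).
\end{equation*}
\end{corollary}
\begin{proof}
The out-degrees of a uniformly random orientation have the stable generating function $\prod_{jl\in E}(z_j+z_l)/2$. Their means are $d_j/2$, and $4\Sigma$ is the Laplacian matrix of the graph. We apply \eqref{eq:independent}, where $\eta$ has order $m/d$, and use $2^{-n}\binom{n}{n/2}=(1+\pi n/2)^{-1/2}e^{O(1/n)}$.
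\end{proof}

For the complete graph on $d+1$ vertices, deleting one coordinate gives $\det(4\Sigma)=(d+1)^{d-1}$ and $\tr\Sigma^{-1}=O(1)$. By Theorem~\ref{th:local}, $\mathrm{EO}/\widehat{\mathrm{EO}}$ then has order $d$, so the error term is attained.

\subsection{Zero-One Matrices with Given Margins}
We count the zero-one matrices with given row and column sums which vanish outside an arbitrary set $E$ of positions. Let $m$ be the total number of rows and columns. We assume that such a matrix exists, and we remove all positions whose entry is forced. Let $(p_e)_{e\in E}$ be the matrix with entries in $(0,1)$ and the given margins that maximises
\begin{equation*}
\mathcal H=-\sum_{e\in E}\bigl(p_e\log p_e+(1-p_e)\log(1-p_e)\bigr).
\end{equation*}
For independent entries with means $p_e$, each matrix with the given margins has probability $e^{-\mathcal H}$, see \cite{BH10}. The vector of row sums and negated column sums has the stable generating function $\prod_{e=(j,l)}(1-p_e+p_ez_j/z'_l)$. Let $\sigma_j^2$ be the sum of $p_e(1-p_e)$ along the row or column $j$. By \eqref{eq:independent}, the number of matrices is
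\begin{equation*}
e^{\mathcal H}\prod_{j=1}^m(1+2\pi\sigma_j^2)^{-1/2}\exp\Bigl(O\Bigl(\eta\log\frac{em}\eta\Bigr)\Bigr),\qquad \eta=\sum_{j=1}^m\frac1{1+\sigma_j^2}.
\end{equation*}
The last factor is $e^{o(m)}$ whenever most $\sigma_j$ tend to infinity. In this generality, Barvinok~\cite{Barvinok} obtained the estimate $e^{\mathcal H}$ up to a factor $e^{O(m\log m)}$. For tame margins without prescribed zeros, the asymptotic formula of \cite{BH13} is more precise than ours.

\subsection{Occupation Numbers}
Let a random subset of a finite set have a strongly Rayleigh distribution, and let $X_1,\ldots,X_m$ count its points in disjoint regions. Then $\bfX$ is real stable, so all our results apply, for any number of regions. This covers, for instance, the numbers of edges of each colour in a random spanning tree of an arbitrary edge-coloured graph.

Another special case arises when independent balls, each with its own distribution, are thrown into $m+1$ boxes. Normal approximation in total variation was studied here by Valiant and Valiant~\cite{VV}. Let $\lambda>0$ be the second smallest eigenvalue of the variance-covariance matrix of all $m+1$ counts. Diakonikolas, Kane and Stewart~\cite{DKS} obtained the distance $O(m^{7/2}\sqrt{\log^3(\lambda)/\lambda})$ to a discrete normal distribution. After omitting one box, we have $(\Sigma^{-1})_{jj}\le2/\lambda$. Thus \eqref{eq:TV} gives $O(\sqrt{m/\lambda})$.

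\section{Quadratic Forms Attached to a Stable Polynomial}\label{sec:forms}
Real stability is preserved by translation, tilting, deleting coordinates, replacing several coordinates by their sum, conditioning on the value of a coordinate, and adding an independent real stable vector. These are the standard closure properties of stable polynomials, see \cite[Lemma~2.4]{Wagner}.

We first collect the one-dimensional estimates that we need. They are classical in nature.

\begin{lemma}\label{le:one}
Let $X$ be real stable in dimension one, with mean $\mu$ and variance $\sigma^2$. Then
\begin{equation}\label{eq:one}
\log\P(X=x)\le-\frac12\log\bigl(2\pi(1+\sigma^2)\bigr)+O\Bigl(\frac1{1+\sigma^2}\Bigr)
\end{equation}
for all $x\in\Z$, with equality if $x=\mu$. If $\sigma\ge1$, then $H(X)\ge\frac12\log(2\pi e\sigma^2)-C\sigma^{-2}$.
\end{lemma}
\begin{proof}
Up to translation, $X$ is a sum of independent Bernoulli variables with parameters $p_\alpha$. For $F(\zeta)=\log\E(e^{\zeta X})$, we have $F''(\zeta)=\sum_\alpha p_\alpha(1-p_\alpha)e^\zeta(1-p_\alpha+p_\alpha e^\zeta)^{-2}$. Therefore
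\begin{equation}\label{eq:Bernoulli}
\begin{gathered}
\abs{F'''}\le F''\text{ on }\R,\qquad F''(\zeta),\,F'''(\zeta),\,F^{(4)}(\zeta)=O(\sigma^2)\text{ for complex }\abs\zeta\le1,\\
\abs{\E(e^{i\vartheta X})}\le\exp\bigl(-\sigma^2(1-\cos\vartheta)\bigr)\text{ for }\vartheta\in\R,
\end{gathered}
\end{equation}
the last bound being checked factor by factor. This bound and Fourier inversion give \eqref{eq:one}.

Let $\mu\in\Z$. For $\sigma\ge1$ and $\abs\vartheta\le\sigma^{-3/4}$, we have
\begin{equation*}
\Re\,\E(e^{i\vartheta(X-\mu)})=e^{-\sigma^2\vartheta^2/2}\bigl(1+O(\sigma^2\vartheta^4+\sigma^4\vartheta^6)\bigr).
\end{equation*}
This gives equality in \eqref{eq:one} for large $\sigma$. For bounded $\sigma$, it follows from Chebyshev's inequality and Darroch's theorem~\cite{Darroch} that an integer mean of a Bernoulli sum is a mode.

Finally, let $\sigma\ge1$, $r=x-\mu$ and $\kappa=F'''(0)$. If $\abs r\le\sigma^2$, we apply \eqref{eq:one} to the tilt by $r/\sigma^2$ and expand $F$ and $\log F''$ around $0$. This yields
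\begin{equation*}
-\log\P(X=x)\ge\frac12\log(2\pi\sigma^2)+\frac{r^2}{2\sigma^2}+\frac{\kappa r}{2\sigma^4}-\frac{\kappa r^3}{6\sigma^6}-C\Bigl(\frac1{\sigma^2}+\frac{r^4}{\sigma^6}\Bigr).
\end{equation*}
For $\abs r>\sigma^2$, the same inequality follows from \eqref{eq:one}, as $r^4/\sigma^6$ dominates the other terms containing $r$. The third central moment is $\kappa=O(\sigma^2)$ and the fourth is $O(\sigma^4)$. Taking expectations completes the proof.
\end{proof}

Now let $\bfX$ be real stable in dimension $m$. We append the coordinate $X_0=-X_1-\cdots-X_m$. The extended vector is real stable, because homogenisation preserves stability of polynomials with non-negative coefficients~\cite[Theorem~4.5]{BBL}. We index vectors by $0,\ldots,m$ and identify $\R^m$ with the subspace $v_0=0$. Set $w_{jl}=-\Cov(X_j,X_l)$ for $j\ne l$ and $w_{jj}=0$. Since the sum of the coordinates is constant,
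\begin{equation*}
\sigma_j^2:=\Var(X_j)=\sum_{l=0}^mw_{jl},\qquad\Sigma[\bfv]=\sum_{0\le j<l\le m}w_{jl}\abs{v_j-v_l}^2.
\end{equation*}
Let $\kappa(\bfu,\bfv,\bfv')$ be the joint third cumulant of $\ip\bfu\bfX$, $\ip\bfv\bfX$ and $\ip{\bfv'}\bfX$, extended trilinearly to complex vectors. The matrix $K_{\bfu}=(\kappa(\bfu,\bfe_j,\bfe_l))_{1\le j,l\le m}$ is the derivative of $\Sigma$ under tilting in direction $\bfu$.

\begin{definition}
For $0\le j\le m$ and real $\bfv$, we define the quadratic forms
\begin{equation*}
D_j[\bfv]=\sum_{l=0}^mw_{jl}(v_l-v_j)^2,\qquad Q_j[\bfv]=\kappa(\bfe_j,\bfv,\bfv)+2D_j[\bfv].
\end{equation*}
\end{definition}

All these forms are unchanged when a constant is added to all coordinates of an argument. As matrices, they are always restricted to $\R^m$.

We use the theorem of Helton and Vinnikov~\cite{HV} in the form given by Lewis, Parrilo and Ramana~\cite{LPR}. It states the following. Let $g(x,y,s)$ be a real homogeneous polynomial of degree $N$ with $g(1,0,0)=1$ which has only real zeros in $x$ for all real $y$ and $s$. Then $g=\det(xI+yP+sB)$ for real symmetric $N\times N$ matrices $P$ and $B$. A similar representation is used to prove convexity of logarithmic derivatives in \cite{MSS}.

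\begin{lemma}\label{le:Q}
We have $w_{jl}\ge0$, $0\preceq D_j\preceq Q_j$ and $\sum_{j=0}^mQ_j=4\Sigma$. Furthermore,
\begin{align}
\abs{\kappa(\bfe_j,\bfu,\bfv)}&\le\sqrt{Q_j[\bfu]Q_j[\bfv]}&&\text{for all complex $\bfu$ and $\bfv$},\label{eq:CS}\\
Q_j[\bfv]&\le3\sum_lw_{jl}v_l&&\text{if $v_j=0$ and $0\le v_l\le1$ for all $l$}.\label{eq:positive}
\end{align}
In particular, $\tr Q_j\le6\sigma_j^2$ and $Q_j[\bfv]=O(\sigma_j^2\norm\bfv^2)$.
\end{lemma}
\begin{proof}
After a translation, the generating function $G$ of $(X_0,\ldots,X_m)$ is a homogeneous polynomial. Fix $j$ and a real $\bfv$ with $v_j=0$. By stability and the theorem just quoted,
\begin{equation*}
G(x\bfone+y\bfe_j+s\bfv)=\det(xI+yP+sB).
\end{equation*}
As $G$ is positive on the positive orthant, the matrix on the right is positive semi-definite whenever the argument on the left is non-negative. We may take $P=\diag(p_\alpha)$. Then $0\le p_\alpha\le1$, and
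\begin{equation*}
g:=\E\bigl((1+y)^{X_j}\bigr)=\prod_\alpha d_\alpha,\qquad d_\alpha=1+p_\alpha y,
\end{equation*}
so the $p_\alpha$ do not depend on $\bfv$. After a rotation in each eigenspace of $P$, the entries $b_\alpha=b_\alpha(\bfv):=B_{\alpha\alpha}$ agree whenever the $p_\alpha$ agree.

Let $V=\ip\bfv\bfX$ and $\bfv^2=(v_l^2)_l$. We write $\E_y$ and $\Var_y$ for mean and variance under the weights $(1+y)^{X_j}/g$. Differentiating once and twice with respect to $s$, at $x=1$ and $s=0$, gives
\begin{equation}\label{eq:representation}
\E_y(V)=\sum_\alpha\frac{b_\alpha(\bfv)}{d_\alpha},\qquad
\Var_y(V)=\sum_\alpha\frac{b_\alpha(\bfv^2)}{d_\alpha}-\sum_{\alpha,\beta}\frac{B_{\alpha\beta}^2}{d_\alpha d_\beta}.
\end{equation}
By uniqueness of partial fractions, $b_\alpha$ is a linear functional of $\bfv$. It is non-negative on non-negative vectors, and $b_\alpha(\bfone-\bfe_j)=1-p_\alpha$. Differentiating \eqref{eq:representation} at $y=0$ yields
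\begin{equation}\label{eq:derivatives}
\sum_lw_{jl}v_l=\sum_\alpha p_\alpha b_\alpha(\bfv),\qquad\kappa(\bfe_j,\bfv,\bfv)=2\tr(PB^2)-D_j[\bfv].
\end{equation}
Hence $w_{jl}\ge0$ and
\begin{equation}\label{eq:Q}
Q_j[\bfv]=D_j[\bfv]+2\tr(PB^2)\ge\max\bigl\{D_j[\bfv],\abs{\kappa(\bfe_j,\bfv,\bfv)}\bigr\}.
\end{equation}
Thus $K_{\bfe_j}=Q_j^{1/2}RQ_j^{1/2}$ for a contraction $R$, which gives \eqref{eq:CS}. The sum of the $Q_j$ is $4\Sigma$ because $\kappa(\bfone,\cdot,\cdot)=0$ and $\sum_jD_j=2\Sigma$.

Under the assumption in \eqref{eq:positive}, we have $0\preceq B\preceq I$. Therefore $\tr(PB^2)\le\tr(PB)=\sum_lw_{jl}v_l$, and \eqref{eq:positive} follows. For the last two assertions, apply it to $\bfe_l$ and $\bfone-\bfe_j$, and to suitable multiples of the positive and negative parts of $\bfv-v_j\bfone$.
\end{proof}

For every complex $m\times m$ matrix $M$, Lemma~\ref{le:Q} and the Cauchy--Schwarz inequality give
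\begin{equation}\label{eq:trace}
\abs{\tr(K_\bfu M)}=\abs[\Big]{\sum_{j=1}^m\kappa(\bfe_j,\bfu,M\bfe_j)}\le\sum_{j=1}^m\sqrt{Q_j[\bfu]\cdot4\Sigma[M\bfe_j]}\le4\sqrt{\Sigma[\bfu]\tr(M^*\Sigma M)}.
\end{equation}

The next lemma selects the coordinate to be eliminated.

\begin{lemma}\label{le:select}
Let $\Sigma$ be non-singular, $a\ge0$, $\Gamma=(aI+\Sigma)^{-1}$ and $T=\tr\Gamma$. Let $\eta_1,\ldots,\eta_m\ge0$ have sum at most $T$. Then there is a $j\in\{1,\ldots,m\}$ such that
\begin{equation*}
\tr(\Gamma Q_j)\le4+C\sigma_j\sqrt{\Gamma_{jj}},\qquad\tr(\Gamma^2Q_j)\le C\Gamma_{jj},\qquad\eta_j\le C\Gamma_{jj}.
\end{equation*}
\end{lemma}
\begin{proof}
We extend $\Gamma$ by a zero row and column with index $0$. Note that $\Gamma\Sigma\Gamma\preceq\Gamma$ and $(\Sigma\Gamma)_{jj}\le1$. For non-negative $\bfu\in\R^m$, the symmetry of $w_{jl}$ gives
\begin{align*}
\sum_ju_j\tr(\Gamma D_j)&=\sum_{j,l}u_jw_{jl}(\Gamma_{jj}+\Gamma_{ll}-2\Gamma_{jl})=\sum_{j,l}w_{jl}(u_j+u_l)(\Gamma_{jj}-\Gamma_{jl})\\
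&\le\sum_{j=1}^m\Bigl(2u_j(\Sigma\Gamma)_{jj}+\sqrt{D_j[\bfu]D_j[\Gamma\bfe_j]}\Bigr)\le2\sum_ju_j+\sqrt{2\Sigma[\bfu]T}.
\end{align*}
In the last step, we used $D_j\preceq\Sigma$ and $\sum_jD_j=2\Sigma$. Set $q_j=\tr(\Gamma Q_j)$. Together with \eqref{eq:trace} and $\Sigma[\bfu]\le2\sum_j\sigma_j^2u_j^2$, we obtain
\begin{equation*}
\sum_{j=1}^mu_j(q_j-4)\le7\Bigl(2T\sum_{j=1}^m\sigma_j^2u_j^2\Bigr)^{1/2}.
\end{equation*}
The choice $u_j=(q_j-4)_+/\sigma_j^2$ shows that $\sum_j(q_j-4)_+^2/\sigma_j^2\le98T$. Moreover, $\sum_j\tr(\Gamma^2Q_j)\le4\tr(\Gamma^2\Sigma)\le4T$. So the numbers $(q_j-4)_+^2/\sigma_j^2+\tr(\Gamma^2Q_j)+\eta_j$ add up to at most $103\sum_j\Gamma_{jj}$, and one of them is at most $103\,\Gamma_{jj}$.
\end{proof}

We now describe the effect of conditioning. Fix $j\ge1$ with $\sigma=\sigma_j>0$. Let $\Sigma_x$ be the variance-covariance matrix of $(X_l)_{l\ne0,j}$ given $X_j=x$. Let $J\colon\R^{m-1}\to\R^m$ insert the coordinate $v_j=\sigma^{-2}\sum_lw_{jl}v_l$. Then $\abs{v_j}\le\norm\bfv$, and $\ip{J\bfv}\bfX$ is uncorrelated with $X_j$. We set
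\begin{equation*}
S=J^\top\Sigma J,\qquad\tQ=J^\top Q_jJ.
\end{equation*}
Thus $S$ is the Schur complement of the entry $\Sigma_{jj}$, and $\tQ\preceq4S$.

\begin{lemma}\label{le:condition}
For every value $x$ of $X_j$, there is an $\eps(x)\ge0$ with
\begin{equation*}
-\eps(x)\tQ\preceq\Sigma_x-S\preceq\eps(x)\tQ
\end{equation*}
such that, with $r=x-\E(X_j)$,
\begin{align}
\eps(x)&=O\Bigl(\frac{1+\abs r+r^4\sigma^{-4}}{1+\sigma^2}\Bigr)&&\text{if }\abs r\le\sigma^2/2,\label{eq:central}\\
\P(X_j=x)\,\eps(x)&=O\bigl(\sigma^2e^{-\abs r/\sigma}\bigr)&&\text{if }\sigma\ge1.\label{eq:tail}
\end{align}
If $\sigma\ge1$, we also have $\E(\Sigma_{X_j})\succeq S-C\sigma^{-2}\tQ$.
\end{lemma}
\begin{proof}
Let $V=\ip\bfv\bfX$ be uncorrelated with $X_j$. After subtracting $v_j\bfone$ from $\bfv$, we may use the notation of the proof of Lemma~\ref{le:Q}. We write $\bar V=V-\E(V)$, $Q=Q_j[\bfv]$, $\pi_x=\P(X_j=x)$ and $z=1+y$. The Cauchy--Schwarz inequality for the positive functional $b_\alpha$ gives $b_\alpha^2\le(1-p_\alpha)b_\alpha(\bfv^2)$. In particular, $b_\alpha=0$ if $p_\alpha=1$, and we omit such indices when dividing by $1-p_\alpha$. By \eqref{eq:derivatives} and \eqref{eq:Q},
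\begin{equation}\label{eq:sums}
\sum_\alpha\frac{p_\alpha b_\alpha^2}{1-p_\alpha}\le\sum_\alpha p_\alpha b_\alpha(\bfv^2)\le Q,\qquad
\sum_\alpha p_\alpha\abs{b_\alpha}\le\sigma\sqrt Q,\qquad
\sum_{\alpha,\beta}p_\alpha B_{\alpha\beta}^2\le Q.
\end{equation}

Since $\sum_\alpha p_\alpha b_\alpha=-\Cov(V,X_j)=0$, the identities \eqref{eq:representation} become
\begin{equation*}
\E(\bar Vz^{X_j})=-g\sum_\alpha\frac{b_\alpha p_\alpha y}{d_\alpha}=g\sum_\alpha\frac{b_\alpha p_\alpha^2y^2}{d_\alpha}
\end{equation*}
and
\begin{multline*}
\frac1g\,\E\bigl((\bar V^2-\Var V)z^{X_j}\bigr)=\sum_{\alpha\ne\beta}\frac{b_\alpha b_\beta p_\alpha^2p_\beta^2y^4}{d_\alpha d_\beta}-\sum_\alpha\frac{b_\alpha(\bfv^2)p_\alpha y}{d_\alpha}\\
+\sum_{\alpha\ne\beta}B_{\alpha\beta}^2\Bigl(\frac{p_\alpha y}{d_\alpha d_\beta}+\frac{p_\beta y}{d_\beta}\Bigr)+\sum_\alpha b_\alpha^2\Bigl(p_\alpha^2y^2-2p_\alpha y+\frac{4p_\alpha y}{d_\alpha}\Bigr).
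\end{multline*}
The last sum collects the diagonal terms $b_\alpha^2(p_\alpha^4y^4/d_\alpha^2-1/d_\alpha^2+1)$.

From now on, we regard $g$ as a polynomial in $z$. Let $c_n(x)$ be the maximum of $\abs{[z^x](z-1)^nh(z)}$ over all $h$ obtained from $g=\prod_\alpha d_\alpha$ by omitting at most two factors. By \eqref{eq:sums},
\begin{equation}\label{eq:conditional}
\begin{aligned}
\pi_x\abs{\E(\bar V\mid X_j=x)}&\le\sigma\sqrt Q\,c_2(x),\\
\pi_x\abs{\E(\bar V^2\mid X_j=x)-\Var V}&\le CQ\bigl(c_1(x)+c_2(x)+\sigma^2c_4(x)\bigr).
\end{aligned}
\end{equation}

Let $\abs r\le\sigma^2/2$. By \eqref{eq:Bernoulli}, tilting $X_j$ by $\tau$ changes its variance by a factor of at most $e^{\abs\tau}$. So there is a $\tau$ with $\abs\tau\le2\abs r/\sigma^2\le1$ for which the tilted mean is $x$. By Lemma~\ref{le:one}, $\pi_x$ has exact order $g(e^\tau)e^{-\tau x}/(1+\sigma)$. Also, $h(e^\tau)$ has the same order as $g(e^\tau)$. The function $\varphi(\vartheta)=e^{-ix\vartheta}h(e^{\tau+i\vartheta})/h(e^\tau)$ is the characteristic function of a translated Bernoulli sum with mean in $[-2,2]$ and variance between $\sigma^2/e-1/2$ and $e\sigma^2$. For $\abs\vartheta\le\pi$, \eqref{eq:Bernoulli} therefore gives
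\begin{equation*}
\abs{\varphi(\vartheta)}\le Ce^{-\sigma^2\vartheta^2/C},\qquad\abs{\Im\varphi(\vartheta)}\le C\abs{\varphi(\vartheta)}\bigl(\abs\vartheta+\sigma^2\abs\vartheta^3\bigr).
\end{equation*}
We apply Cauchy's formula on the circle $z=e^{\tau+i\vartheta}$, where $z-1=i\vartheta+O(\abs\tau+\vartheta^2)$. For $n=1$, the summand $i\vartheta$ contributes only through $\Im\varphi$, because the coefficient is real. We obtain
\begin{equation*}
\frac{c_1(x)}{\pi_x}=O\Bigl(\abs\tau+\frac1{1+\sigma^2}\Bigr),\qquad\frac{c_n(x)}{\pi_x}=O\Bigl(\abs\tau^n+\frac1{(1+\sigma)^n}\Bigr)\quad(n=2,4).
\end{equation*}
Inserting this into \eqref{eq:conditional} proves \eqref{eq:central}, along with
\begin{equation}\label{eq:mean-central}
\E(\bar V\mid X_j=x)^2\le CQ\,\frac{1+r^4\sigma^{-4}}{1+\sigma^2}.
\end{equation}

Now let $\sigma\ge1$ and let $x$ be arbitrary. Chernoff's bound with parameter $\pm1/\sigma$ gives $c_n(x)=O(e^{-\abs r/\sigma})$ for $0\le n\le4$. Take independent Bernoulli variables $\xi_\alpha$ with parameters $p_\alpha$, and set $\xi=\sum_\alpha\xi_\alpha$ and $U=\sum_\alpha b_\alpha(p_\alpha-\xi_\alpha)/(1-p_\alpha)$. Then $\E(Uz^\xi)=\E(\bar Vz^{X_j})$. We use Jensen's inequality, expand $U^2$ into off-diagonal and diagonal terms, and apply \eqref{eq:sums}. This gives
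\begin{equation}\label{eq:mean-tail}
\begin{aligned}
\pi_x\E(\bar V\mid X_j=x)^2\le[z^x]\,\E(U^2z^\xi)&\le\sigma^2Qc_2(x)+Q\bigl(c_0(x)+c_0(x-1)\bigr)\\
&=O\bigl(Q\sigma^2e^{-\abs r/\sigma}\bigr).
\end{aligned}
\end{equation}
Together with \eqref{eq:conditional}, this proves \eqref{eq:tail}. Finally, \eqref{eq:mean-central} for $\abs r\le\sigma^2/2$ and \eqref{eq:mean-tail} for the remaining $x$ show that $\Var(\E(V\mid X_j))=O(Q/\sigma^2)$. By the law of total variance, this is the last assertion.
\end{proof}

\section{Proof of the Upper Bound and of the Berry--Esseen Inequality}\label{sec:upper}
Let $L$ be a large absolute constant, on which $C$ and the $O$-constants in the induction steps do not depend. For positive semi-definite matrices of any size, we set
\begin{equation*}
\Theta(\Sigma)=\tfrac12\log\det(2\pi\Sigma)-L\tr\Sigma^{-1},
\end{equation*}
with the value $-\infty$ for singular matrices and $0$ for the empty matrix. In this section, $\Gamma=\Sigma^{-1}$. Let $\Sigma_{-l}$ be obtained by deleting row and column $l$. The formulas for the determinant and inverse of a block matrix give
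\begin{equation}\label{eq:delete}
\Theta(\Sigma_{-l})-\Theta(\Sigma)=\frac12\log\frac{\Gamma_{ll}}{2\pi}+L\frac{(\Gamma^2)_{ll}}{\Gamma_{ll}}\ge\frac12\log\frac{\Gamma_{ll}}{2\pi}+L\Gamma_{ll}.
\end{equation}
This is at least $1$ if $\Gamma_{ll}\ge L^{-3/4}$. Such a coordinate will simply be deleted. If there is none, we condition on a coordinate and use the following lemma.

\begin{lemma}\label{le:Theta}
Let $\Gamma_{ll}\le L^{-3/4}$ for all $l$, and let $j$ be given by Lemma~\ref{le:select} with $a=0$. Set $\sigma=\sigma_j$, $\gamma=\Gamma_{jj}$, $q=\tr(\Gamma Q_j)$ and $q'=\tr(\Gamma^2Q_j)$. Then
\begin{gather}
\sigma^{-2}\le\gamma\le L^{-3/4},\qquad\tr(S^{-1}\tQ)\le q=O(\sigma\sqrt\gamma),\qquad q'=O(\gamma),\label{eq:parameters}\\
\Theta(S)=\Theta(\Sigma)-\tfrac12\log(2\pi\sigma^2)+L\gamma.\label{eq:Schur}
\end{gather}
If $\eps=\eps(x)\le1/8$, then
\begin{equation}\label{eq:step}
\Theta(\Sigma_x)\ge\Theta(S)+\tfrac12\tr\bigl(S^{-1}(\Sigma_x-S)\bigr)-2\eps^2q-2L\eps q'.
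\end{equation}
\end{lemma}
\begin{proof}
We have $\det S=\sigma^{-2}\det\Sigma$ and $S^{-1}=\Gamma_{-j}$, which gives \eqref{eq:Schur}. Furthermore, $JS^{-1}J^\top=\Gamma-\sigma^{-2}\bfe_j\bfe_j^\top$. With Lemma~\ref{le:select}, this gives \eqref{eq:parameters}. As $JS^{-1}\bfe_l=\Gamma\bfe_l$ for $l\ne j$, we also have $\tr(S^{-2}\tQ)\le q'$.

The matrix $E=S^{-1/2}(\Sigma_x-S)S^{-1/2}$ satisfies $-R\preceq E\preceq R$ with $R=\eps S^{-1/2}\tQ S^{-1/2}\preceq4\eps I\preceq I/2$. From $\tr((R-E)(R+E))\ge0$, we get $\tr E^2\le\tr R^2\le4\eps^2q$. Now \eqref{eq:step} follows from $\log\det(I+E)\ge\tr E-\tr E^2$ and $(I+E)^{-1}\preceq(I-R)^{-1}\preceq I+2R$.
\end{proof}

In both parts of Theorem~\ref{th:bounds}, we may assume that $\bfk=\bfzero$ and that
\begin{equation}\label{eq:support}
\text{$\bfzero$ and $\pm\bfe_1,\ldots,\pm\bfe_m$ have positive probability.}
\end{equation}
To achieve \eqref{eq:support}, add to each coordinate an independent variable with generating function proportional to $(1+\delta z)^n(1+\delta/z)^n$, where $n$ is large and fixed. This preserves real stability and the mean, and both inequalities pass to the limit $\delta\to0$.

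Under \eqref{eq:support}, the function $f(\bft)=\log\E(e^{\ip\bft\bfX})$ tends to infinity with $\norm\bft$. The variance-covariance matrix $\Sigma(\bft)$ of the tilt by $\bft$ is non-singular, and it is bounded in $\bft$ because $\bfX$ is bounded.

\begin{proof}[Proof of \eqref{eq:upper}]
We show $\log\P(\bfX=\bfzero)\le-\Theta(\Sigma)$ by induction on $m$, the case $m=0$ being trivial. For the tilt by $\bft$, the assertion reads $\log\P(\bfX=\bfzero)\le f(\bft)-\Theta(\Sigma(\bft))$. The right hand side attains its minimum, and it suffices to treat a minimiser. After tilting, we assume that $\bft=\bfzero$ is one.

If $\Gamma_{ll}\ge L^{-3/4}$ for some $l$, we apply the induction hypothesis to $\bfX$ without its $l$-th coordinate and use \eqref{eq:delete}. Otherwise, let $j$ be as in Lemma~\ref{le:Theta}. The derivative with respect to $t_j$ vanishes at $\bfzero$, so
\begin{equation*}
\abs{\E(X_j)}=\abs[\big]{\tfrac12\tr(\Gamma K_{\bfe_j})+L\tr(\Gamma^2K_{\bfe_j})}\le\frac q2+Lq'=O(L^{1/4}\sigma\sqrt\gamma).
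\end{equation*}
Here we used $L\gamma\le L^{1/4}$ and $\sigma\sqrt\gamma\ge1$. For large $L$, this bound is at most $\sigma\le\sigma^2/2$. By \eqref{eq:central}, $\eps=\eps(0)=O(L^{1/4}\sqrt\gamma/\sigma)=O(L^{-1/2})$. Thus $\eps q=O(L^{1/4}\gamma)$ and $L\eps q'=O(L^{1/2}\gamma)$. The trace in \eqref{eq:step} is at least $-\eps q$. Hence the matrix $\Sigma_0$ conditioned on $X_j=0$ satisfies
\begin{equation*}
\Theta(\Sigma_0)\ge\Theta(\Sigma)-\tfrac12\log(2\pi\sigma^2)+L\gamma/2.
\end{equation*}
By Lemma~\ref{le:one}, $\log\P(X_j=0)\le-\frac12\log(2\pi\sigma^2)+C\gamma$. The induction hypothesis for the conditioned vector completes the proof if $L$ is large.
\end{proof}

For the entropy, we have to condition on all values of $X_j$, including those for which $\Sigma_x$ degenerates. We therefore replace $\Theta$ by
\begin{equation*}
\Theta^*(\Sigma)=\max_W\bigl(\Theta(\Sigma_W)+\abs W/2\bigr),
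\end{equation*}
where $W$ runs through all sets of indices, including the empty set.

\begin{lemma}\label{le:Lipschitz}
For positive semi-definite $A$ and $A'$, we have
\begin{equation*}
0\le\Theta^*(A+A')-\Theta^*(A)\le\frac\pi2\max_{\bfv\in[-1,1]^m}A'[\bfv].
\end{equation*}
\end{lemma}
\begin{proof}
As $\Theta^*\ge0$ and $\Theta$ tends to $-\infty$ at singular matrices, $\tau\mapsto\Theta^*(A+\tau A')$ is locally a maximum of finitely many smooth functions. Its right derivative is $\tr(MA'_W)$ for some maximising $W$, where $M=\frac12\Gamma+L\Gamma^2$ and $\Gamma=((A+\tau A')_W)^{-1}$. By maximality, \eqref{eq:delete} is at most $1/2$ for all $l\in W$. This implies $\Gamma_{ll}\le L^{-3/4}$ and $L(\Gamma^2)_{ll}\le\frac12\Gamma_{ll}\log(2\pi e/\Gamma_{ll})$. So $M$ is positive semi-definite with diagonal entries at most $1$. For all such $M$, the positive semi-definite case of Grothendieck's inequality (see \cite{Nesterov}) states that $0\le\tr(MA'_W)\le\frac\pi2\max_{\bfv\in[-1,1]^W}A'_W[\bfv]$.
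\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:BE}]
We first show $H(\bfX)\ge\Theta^*(\Sigma)$ for all real stable $\bfX$, by induction on $m$. If the maximum is attained at a proper subset $W$, we use $H(\bfX)\ge H((X_l)_{l\in W})$. Otherwise, $\Sigma$ is non-singular, and Lemma~\ref{le:Theta} applies by \eqref{eq:delete}. In particular, $\sigma\ge L^{3/8}$ is large.

Call $x$ central if $\abs{x-\E(X_j)}\le\sigma^{5/4}$. For central $x$, we have $\eps(x)=O(\sigma^{-3/4})$ by \eqref{eq:central}. Then \eqref{eq:step} gives
\begin{equation}\label{eq:step-entropy}
\Theta^*(\Sigma_x)\ge\Theta(S)+\frac{m-1}2+\frac12\tr\bigl(S^{-1}(\Sigma_x-S)\bigr)-\Delta(x)
\end{equation}
with $\Delta(x)=2\eps(x)^2q+L\gamma/4$. For the other $x$, we use $S\preceq\Sigma_x+\eps(x)\tQ$, Lemma~\ref{le:Lipschitz} and $\tQ[\bfv]=O(\sigma^2\norm\bfv^2)$. As the trace is at most $\eps(x)q=O(\sigma\eps(x))$, \eqref{eq:step-entropy} holds with $\Delta(x)=C\sigma^2\eps(x)$.

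We take expectations over $x=X_j$. The eighth central moment of $X_j$ is $O(\sigma^8)$, so by \eqref{eq:central}, the central values contribute $O(\sigma^{-2})$ to the mean of $\eps(x)^2$. By \eqref{eq:tail}, the other values contribute $O(\sigma^{-2})$ to the mean of $\sigma^2\eps(x)$. By the last part of Lemma~\ref{le:condition}, the mean of the trace is at least $-Cq/\sigma^2$. Since $q/\sigma^2=O(\gamma)$ and $\sigma^{-2}\le\gamma$, we conclude from \eqref{eq:Schur} that
\begin{equation*}
\E\bigl(\Theta^*(\Sigma_{X_j})\bigr)\ge\Theta^*(\Sigma)-\tfrac12\log(2\pi e\sigma^2)+L\gamma/2.
\end{equation*}
The chain rule for entropy and the induction hypothesis give $H(\bfX)\ge H(X_j)+\E(\Theta^*(\Sigma_{X_j}))$. Lemma~\ref{le:one} now completes the induction.

Let $\bfU$ be uniform on $[-\frac12,\frac12]^m$ and independent of $\bfX$. The differential entropy of $\bfX+\bfU$ is $H(\bfX)$. Hence its relative entropy with respect to $\bfY$ is
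\begin{equation*}
\tfrac12\log\det(2\pi e\Sigma)+\tfrac1{24}\tr\Sigma^{-1}-H(\bfX)\le\bigl(L+\tfrac1{24}\bigr)\tr\Sigma^{-1}.
\end{equation*}
Relative entropy is non-negative, so \eqref{eq:entropy} follows. By Pinsker's inequality, $\bfX+\bfU$ and $\bfY$ have total variation distance $O(\sqrt{\tr\Sigma^{-1}})$. Rounding gives \eqref{eq:TV}.

To deduce \eqref{eq:Kolmogorov}, we have to move $\bfx$ by at most $1/2$ in each coordinate. So it suffices to bound the sum of the partial derivatives of $\P(\bfY\le\bfx)$. We use an argument of Nazarov~\cite{Nazarov}. The $j$-th derivative is $\omega_j\Phi'(h_j)/\sigma_j$, where $h_j=(x_j-\E(Y_j))/\sigma_j$ and $\omega_j=\P(\bfY\le\bfx\mid Y_j=x_j)$. In coordinates in which $\bfY$ is standard normal, consider the points outside the polyhedron $\{\bfY\le\bfx\}$ whose nearest point in it lies in the relative interior of the $j$-th facet. These sets are disjoint and have probabilities $\omega_j(1-\Phi(h_j))$. As $\Phi'(h)^2\le C(1-\Phi(h))$, we get $\sum_j\omega_j^2\Phi'(h_j)^2\le C$. The Cauchy--Schwarz inequality and $\sum_j\sigma_j^{-2}\le\tr\Sigma^{-1}$ finish the proof.
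\end{proof}

\section{The Variance-Covariance Matrix under Tilting}\label{sec:tilt}
In the proof of the lower bound, the saddle point moves whenever a variable is eliminated, and it may move far. The following proposition bounds the resulting change of the variances by a relative entropy. As before, $\bfX$ is real stable and $f(\bft)=\log\E(e^{\ip\bft\bfX})$.

\begin{proposition}\label{prop:tilt}
For all $\bfs$, $\bft\in\R^m$ and every orthonormal basis $\bfv_1,\ldots,\bfv_m$ of $\R^m$,
\begin{equation*}
\sum_{\alpha=1}^m\Bigl(\sqrt{\Sigma(\bft)[\bfv_\alpha]}-\sqrt{\Sigma(\bfs)[\bfv_\alpha]}\Bigr)^2\le C\bigl(f(\bft)-f(\bfs)-\ip{\grad f(\bfs)}{\bft-\bfs}\bigr).
\end{equation*}
\end{proposition}

We set $\bfu=\bft-\bfs$. In this section, $\Sigma$, $w_{jl}$, $\kappa$ and $K$ refer to the tilt by $\bfs+\tau\bfu$ with $0\le\tau\le1$. By Taylor's formula, the bracket on the right hand side is
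\begin{equation*}
\delta=\int_0^1(1-\tau)\Sigma[\bfu]\,d\tau.
\end{equation*}
The weight $1-\tau$ vanishes at the end of the path. We can remove it at the price of truncating the large differences of $\bfu$. Let
\begin{equation*}
\Psi=\Psi(\tau)=\sum_{0\le j<l\le m}w_{jl}\,\psi(\abs{u_j-u_l}),\qquad
\psi(x)=\begin{cases}x^2-x^3/3&\text{if }x\le1,\\x-1/3&\text{if }x\ge1.\end{cases}
\end{equation*}
Note that $\frac23\min\{x,x^2\}\le\psi(x)\le\min\{x,x^2\}$.

\begin{lemma}\label{le:Psi}
We have $\int_0^1\Psi\,d\tau\le6\delta$.
\end{lemma}
\begin{proof}
For $\lambda\in\R$, let $\bfv^\lambda$ have the coordinates $\min\{1,(u_j-\lambda)_+\}$. A direct computation gives
\begin{equation*}
\int_\R\Sigma[\bfv^\lambda]\,d\lambda=\Psi,\qquad\int_\R\Sigma(\bfu,\bfv^\lambda)\,d\lambda=\Sigma[\bfu],
\end{equation*}
where $\Sigma(\cdot,\cdot)$ is the bilinear form of $\Sigma$.

We claim that $\kappa(\bfu,\bfv,\bfv)\le4\Sigma(\bfu,\bfv)$ for $\bfv=\bfv^\lambda$. Up to a constant, $\bfu$ is a non-negative linear combination of $\bfv$, of vectors $-\bfone_A$ with $\bfv=0$ on $A$, and of vectors $\bfone_A$ with $\bfv=1$ on $A$. We check the inequality with each of these in place of $\bfu$. First, $\kappa(\bfv,\bfv,\bfv)\le\sum_jQ_j[\bfv]=4\Sigma[\bfv]$. In the second case, we replace the coordinates in $A$ by their sum and apply \eqref{eq:CS} and \eqref{eq:positive} to this new coordinate. This gives $\abs{\kappa(\bfone_A,\bfv,\bfv)}\le3\Sigma(-\bfone_A,\bfv)$. The third case is the second one for $\bfone-\bfv$.

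Integrating the claim over $\lambda$ yields $\Psi'\le4\Sigma[\bfu]$. As also $\Psi\le\Sigma[\bfu]$, integration by parts gives
\begin{equation*}
\int_0^1\Psi\,d\tau=\int_0^1(1-\tau)(2\Psi+\tau\Psi')\,d\tau\le6\delta.\qedhere
\end{equation*}
\end{proof}

We need a version of \eqref{eq:trace} with $\Psi$ in place of $\Sigma[\bfu]$.

\begin{lemma}\label{le:trace-Psi}
If $M$ is real symmetric with $-I\preceq M\preceq I$, then
\begin{equation*}
\abs{\tr(K_\bfu M)}\le C\sqrt{\Psi\tr(M\Sigma M)}+C\Psi.
\end{equation*}
\end{lemma}
\begin{proof}
For $\lambda\in\R$, let $A=\{j\colon u_j>\lambda\}\subseteq\{0,\ldots,m\}$ and $K^\lambda=K_{\bfone_A}$. This matrix vanishes for large $\abs\lambda$. For a smooth function $\chi$ applied coordinate-wise, $K_{\chi(\bfu)}=\int_\R\chi'(\lambda)K^\lambda\,d\lambda$. Set $E=\diag(e^{iu_j})_{1\le j\le m}$ and $Z_\lambda=I-e^{-i\lambda}E$. Expanding $Z_\lambda K^\lambda Z_\lambda$ gives
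\begin{equation}\label{eq:decomposition}
K_\bfu=EK_{\bfu'}+K_{\bfu'}E-EK_{\bfu''}E+\int_\R Z_\lambda K^\lambda Z_\lambda\,d\lambda
\end{equation}
with $u'_j=ie^{-iu_j}$ and $u''_j=\frac i2e^{-2iu_j}$.

Both $\Sigma[\bfu']$ and $\Sigma[\bfu'']$ are $O(\Psi)$. The rows of $M$ have Euclidean length at most $1$, so
\begin{equation*}
\tr\bigl((EM)^*\Sigma EM\bigr)\le2\tr(M\Sigma M)+2\sum_{j<l}w_{jl}\abs{e^{iu_j}-e^{iu_l}}^2\le2\tr(M\Sigma M)+C\Psi.
\end{equation*}
Multiplying a matrix by $E$ from the right does not change such a trace. Applying \eqref{eq:trace} to $ME$, $EM$ and $EME$ therefore bounds the contribution of the first three terms of \eqref{eq:decomposition} as required.

It remains to show that the integral has trace norm $O(\Psi)$. Fix $\lambda$ such that $A$ and its complement $A^c$ are non-empty. Let $\zeta_j=1-e^{i(u_j-\lambda)}$, and let $\omega_j$ be the sum of $w_{jl}$ over those $l$ which lie on the other side of the partition $\{A,A^c\}$ from $j$. We split $K^\lambda$ into four blocks according to this partition.

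Replace the coordinates in $A$ by their sum, and let $Q$ be the form of this new coordinate, restricted to the indices in $A^c\setminus\{0\}$. By Lemma~\ref{le:Q}, the diagonal block of $K^\lambda$ on these indices is $Q^{1/2}RQ^{1/2}$ for a contraction $R$, and $Q_{jj}\le3\omega_j$. So the same block of $Z_\lambda K^\lambda Z_\lambda$ has trace norm at most $\sum_j\abs{\zeta_j}^2Q_{jj}\le3\sum_j\abs{\zeta_j}^2\omega_j$. Since $K_{\bfone_A}=-K_{\bfone_{A^c}}$, this also holds for the other diagonal block.

For $l\in A^c$ and $A'\subseteq A$, \eqref{eq:CS} and \eqref{eq:positive} give $\abs{\kappa(\bfe_l,\bfone_{A'},\bfone_A)}\le3\omega_l$. Separating positive and negative entries, we get $\sum_{j\in A}\abs{K^\lambda_{jl}}\le6\omega_l$. The same is true with $A$ and $A^c$ interchanged. The trace norm is at most the sum of the absolute values of the entries, and $2\abs{\zeta_j\zeta_l}\le\abs{\zeta_j}^2+\abs{\zeta_l}^2$. Hence the off-diagonal blocks obey the same bound as the diagonal ones.

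Altogether, the trace norm of $Z_\lambda K^\lambda Z_\lambda$ is at most
\begin{equation*}
12\sum_{j\in A}\sum_{l\in A^c}w_{jl}\bigl(\abs{\zeta_j}^2+\abs{\zeta_l}^2\bigr).
\end{equation*}
The pair $(j,l)$ occurs for $u_l\le\lambda<u_j$, and then $\abs{\zeta_j}$ and $\abs{\zeta_l}$ are at most $\min\{2,u_j-u_l\}$. Integration over $\lambda$ gives $O(\Psi)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tilt}]
Let $y_\alpha(\tau)=\Sigma[\bfv_\alpha]$, so that $y'_\alpha=K_\bfu[\bfv_\alpha]$. Let $Y_\alpha$ be the maximum of $y_\alpha$ on $[0,1]$, and let $o_\alpha$ be the difference between its maximum and minimum. We omit indices with $Y_\alpha=0$. The sum to be estimated is at most $Z=\sum_\alpha o_\alpha^2/Y_\alpha$.

For each $\tau$, we apply Lemma~\ref{le:trace-Psi} to $M=\sum_\alpha\operatorname{sign}(y_\alpha')(o_\alpha/Y_\alpha)\bfv_\alpha\bfv_\alpha^\top$, which satisfies $\tr(M\Sigma M)\le Z$. With Lemma~\ref{le:Psi}, we obtain
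\begin{equation*}
Z\le\int_0^1\sum_\alpha\frac{o_\alpha}{Y_\alpha}\abs{y'_\alpha}\,d\tau=\int_0^1\tr(K_\bfu M)\,d\tau\le C\sqrt{Z\delta}+C\delta.
\end{equation*}
Thus $Z=O(\delta)$.
\end{proof}

\section{Proof of the Local Limit Theorem}\label{sec:lower}
Let $a\ge6$ be a large absolute constant, on which $C$ and the $O$-constants in the induction step do not depend. We set
\begin{equation*}
\Lambda(\bft)=\tfrac12\log\det\bigl(2\pi(aI+\Sigma(\bft))\bigr).
\end{equation*}
The condition $\E(\bfX)=\bfzero$ is lost under conditioning, so the induction needs a statement without it.

\begin{lemma}\label{le:lower}
If $\bfX$ is real stable and satisfies \eqref{eq:support}, then
\begin{equation*}
\log\P(\bfX=\bfzero)\ge2\min f-\min(f+\Lambda).
\end{equation*}
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Tilting by $\bfs$ subtracts $f(\bfs)$ from both sides. So we may assume that $f+\Lambda$ is minimal at $\bfzero$. Let $\bft^*$ minimise $f$, and set $\delta=-f(\bft^*)\ge0$. We have to show that
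\begin{equation}\label{eq:goal}
\log\P(\bfX=\bfzero)\ge-2\delta-\Lambda(\bfzero).
\end{equation}

We first choose the coordinate. Let $\Sigma=\Sigma(\bfzero)$, $\Gamma=(aI+\Sigma)^{-1}$ and $T=\tr\Gamma$. Take an orthonormal eigenbasis $(\bfv_\alpha)$ of $\Sigma$ with eigenvalues $y_\alpha$, and set $y_\alpha^*=\Sigma(\bft^*)[\bfv_\alpha]$. Minimality at $\bfzero$, Hadamard's inequality and Proposition~\ref{prop:tilt} with $\bfs=\bft^*$ give
\begin{equation*}
\delta\le\Lambda(\bft^*)-\Lambda(\bfzero)\le\sum_\alpha\log\frac{\sqrt{a+y_\alpha^*}}{\sqrt{a+y_\alpha}}\le\sum_\alpha\frac{\abs{\sqrt{y_\alpha^*}-\sqrt{y_\alpha}}}{\sqrt{a+y_\alpha}}\le C\sqrt{T\delta}.
\end{equation*}
Thus $\delta=O(T)$. Let $\sigma_l(\bft)^2$ be the diagonal entries of $\Sigma(\bft)$. Proposition~\ref{prop:tilt} for the standard basis gives $\sum_l(\sigma_l(\bft^*)-\sigma_l(\bfzero))^2=O(T)$. By Lemma~\ref{le:select}, there is a $j$ such that, with $\sigma=\sigma_j(\bfzero)$, $\gamma=\Gamma_{jj}$ and $q=\tr(\Gamma Q_j)$,
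\begin{equation}\label{eq:choice}
q\le4+C\sigma\sqrt\gamma,\qquad\abs{\sigma_j(\bft^*)-\sigma}\le C\sqrt\gamma.
\end{equation}
Note that $1/(a+\sigma^2)\le\gamma\le1/a$. We abbreviate
\begin{equation*}
p=\P(X_j=0),\qquad\ell=\tfrac12\log\bigl(2\pi(1+\sigma^2)\bigr),\qquad\rho=\max\Bigl\{\gamma,\frac1{1+\sigma^2}\Bigr\}.
\end{equation*}

The remaining coordinates, conditioned on $X_j=0$, again satisfy \eqref{eq:support}. Let $f_0$ and $\Lambda_0$ be the corresponding functions. As $f_0(\bfzero)=0$, the induction hypothesis implies
\begin{equation}\label{eq:three}
\log\P(\bfX=\bfzero)\ge-\log p+2(\log p+\min f_0)-\Lambda_0(\bfzero).
\end{equation}
We estimate the three terms in turn. By Lemma~\ref{le:one},
\begin{equation}\label{eq:first}
-\log p\ge\ell-C\rho.
\end{equation}

For the second term, extend a given $\bft'\in\R^{m-1}$ to $\bft\in\R^m$ in such a way that $X_j$ has mean $0$ under the tilt by $\bft$. This is possible because $X_j$ takes both signs. Under this tilt, the event $X_j=0$ has probability $pe^{f_0(\bft')-f(\bft)}$. So Lemma~\ref{le:one} gives
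\begin{equation*}
\log p+f_0(\bft')\ge f(\bft)-\tfrac12\log\bigl(2\pi\sigma_j(\bft)^2+C\bigr).
\end{equation*}
Let $b=f(\bft)-f(\bft^*)\ge0$. By Proposition~\ref{prop:tilt} and the Cauchy--Schwarz inequality,
\begin{equation*}
\sigma_j(\bft)^2\le\bigl(\sigma_j(\bft^*)+C\sqrt b\bigr)^2\le\bigl(\sigma_j(\bft^*)^2+C^2\bigr)(1+b).
\end{equation*}
We have $b\ge\frac12\log(1+b)$, and $\sigma_j(\bft^*)^2\le\sigma^2+C(1+\sigma^2\gamma)$ by \eqref{eq:choice}. Therefore
\begin{equation}\label{eq:second}
\log p+\min f_0\ge-\delta-\tfrac12\log\bigl(2\pi\sigma_j(\bft^*)^2+C\bigr)\ge-\delta-\ell-C\rho.
\end{equation}

For the third term, we use that $\bfzero$ is a critical point of $f+\Lambda$. With Lemma~\ref{le:Q}, this gives
\begin{equation*}
\abs{\E(X_j)}=\tfrac12\abs{\tr(\Gamma K_{\bfe_j})}\le\frac q2\le\frac{\tr Q_j}{2a}\le\frac{\sigma^2}2.
\end{equation*}
Together with \eqref{eq:choice}, this also shows that $\abs{\E(X_j)}=O(\sigma)$. By \eqref{eq:central}, $\eps=\eps(0)=O((1+q)/(1+\sigma^2))$, and so $\eps q=O(\rho)$ by \eqref{eq:choice}. As $J^\top J\preceq2I$, we have $J^\top\Gamma^{-1}J\preceq2(aI+S)$. Hence
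\begin{equation*}
J(aI+S)^{-1}J^\top\preceq2J(J^\top\Gamma^{-1}J)^{-1}J^\top\preceq2\Gamma.
\end{equation*}
By Lemma~\ref{le:condition} and concavity of $\log\det$, the conditional matrix $\Sigma_0$ satisfies
\begin{equation*}
\log\det(aI+\Sigma_0)\le\log\det(aI+S)+\eps\tr\bigl((aI+S)^{-1}\tQ\bigr)\le\log\det(aI+S)+C\rho.
\end{equation*}
Now $aI+S$ is the Schur complement of the $j$-th diagonal entry of $aI+\Sigma-a\bfe_j\bfe_j^\top$. Thus
\begin{equation*}
\det(aI+S)=\frac{1-a\gamma}{\sigma^2}\det(aI+\Sigma).
\end{equation*}
We claim that $(1+\sigma^2)(1-a\gamma)/\sigma^2\le a^{-\rho}$. If $\rho=1/(1+\sigma^2)$, then $\gamma\ge1/(a+\sigma^2)$ bounds the left hand side by $1/(1+(a-1)\rho)\le a^{-\rho}$. Otherwise, $\rho=\gamma\le1/6$ and $\sigma^{-2}\le2\gamma$, so the left hand side is at most $e^{-(a-2)\gamma}\le a^{-\rho}$. We conclude that
\begin{equation}\label{eq:third}
-\Lambda_0(\bfzero)\ge-\Lambda(\bfzero)+\ell+\frac\rho2\log a-C\rho.
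\end{equation}

Inserting \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third} into \eqref{eq:three}, we see that $\ell$ cancels and
\begin{equation*}
\log\P(\bfX=\bfzero)\ge-2\delta-\Lambda(\bfzero)+\rho\bigl(\tfrac12\log a-C\bigr).
\end{equation*}
For sufficiently large $a$, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:local} and~\ref{th:bounds}]
If $\E(\bfX)=\bfzero$, then $\min f=f(\bfzero)=0$, and Lemma~\ref{le:lower} gives $\log\P(\bfX=\bfzero)\ge-\Lambda(\bfzero)$. This is \eqref{eq:lower} with $C=2\pi a$, and \eqref{eq:upper} was proved in Section~\ref{sec:upper}.

For Theorem~\ref{th:local}, let $\bfX$ have generating function proportional to $G(e^{t_1^*}z_1,\ldots,e^{t_m^*}z_m)$. Its mean is $\bfk$, its variance-covariance matrix is $\Sigma$, and $[\bfz^\bfk]G=e^{f(\bft^*)}\P(\bfX=\bfk)$. We apply Theorem~\ref{th:bounds} and $\det(CI+2\pi\Sigma)\le\det(2\pi\Sigma)\exp(C\tr\Sigma^{-1})$.
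\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:singular}]
Let $A=2\pi\Sigma$ and $\Gamma=(I+A)^{-1}$. The lower bound in \eqref{eq:singular} follows from \eqref{eq:lower} and $\det(CI+A)\le\det(I+A)e^{CT}$.

For the upper bound, choose a random set $W\subseteq\{1,\ldots,m\}$ with probabilities $\det A_W/\det(I+A)$. Then $\P(j\notin W)=\Gamma_{jj}$. Subadditivity and concavity of entropy give $H(W)\le T\log(em/T)$. From $\det A_W\tr A_W^{-1}=\sum_{j\in W}\det A_{W\setminus\{j\}}$, we get $\E(\tr A_W^{-1})\le\E(m-\abs W)=T$. We apply \eqref{eq:upper} to $(X_j)_{j\in W}$ and average over $W$. This yields
\begin{equation*}
\log\P(\bfX=\bfk)\le-\tfrac12\E(\log\det A_W)+CT=-\tfrac12\log\det(I+A)+\tfrac12H(W)+CT,
\end{equation*}
which proves \eqref{eq:singular}.

Now let $w_{jl}\le1$ for $1\le j<l\le m$. Keeping only the summands of $\Sigma[\bfv]$ that involve $j$, we find
\begin{equation*}
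\frac1{\Gamma_{jj}}=\min_{v_j=1}(I+A)[\bfv]\ge1+2\pi w_{j0}+\sum_{l\ge1}\frac{2\pi w_{jl}}{1+2\pi w_{jl}}\ge1+\frac{\sigma_j^2}2.
\end{equation*}
Hence $T\le2\eta$. Write $I+A=D^{1/2}(I-N)D^{1/2}$, where $D$ is the diagonal part of $I+A$. Then $\tr N=0$,
\begin{equation*}
\tr N^2\le\sum_{j,l\ge1}\frac{(2\pi w_{jl})^2}{D_{jj}^2}=O(\eta),\qquad\tr(I-N)^{-1}=\sum_jD_{jj}\Gamma_{jj}=O(m).
\end{equation*}
In terms of the eigenvalues $\nu<1$ of $N$, we have $-\log\det(I-N)=\sum_\nu(-\log(1-\nu)-\nu)\ge0$. The eigenvalues $\nu\le1/2$ contribute at most $\tr N^2$. The number $n$ of the other eigenvalues is at most $m$ and is $O(\eta)$. By Jensen's inequality, they contribute at most $n\log(Cm/n)=O(\eta\log(em/\eta))$. Thus \eqref{eq:independent} follows from \eqref{eq:singular}.
\end{proof}

\end{document}
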